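# Endpoint $L^p$ Bounds for Fundamental Solutions and the Extremal Role of Schrödinger Operators

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $P$ be a nonzero polynomial on $\mathbb R^n$ with complex coefficients, and let $D=-i\partial$. By the theorem of Ehrenpreis [E] and Malgrange [M] there is a distribution $E$ with $P(D)E=\delta$. We ask for which $p$ it can be chosen so that, for every ball $\Omega$,
$$\|E*f\|_{L^p(\Omega)}\le C_\Omega\|f\|_{p},\qquad f\in C_c^\infty(\Omega).\tag{1.1}$$

**Definition 1.1.** A fundamental solution satisfying (1.1) is called an *$L^p$ fundamental solution*.

If one exists, then $P(D)u=f$ has a solution in $L^p(\Omega)$ for each $f\in L^p(\Omega)$. Since $u=E*P(D)u$ for compactly supported $u$, one also has
$$\|u\|_p\le C_\Omega\|P(D)u\|_p,\qquad u\in C_c^\infty(\Omega).\tag{1.2}$$
By duality and interpolation, (1.1) for one exponent $p$ implies (1.1) for all exponents between $p$ and $p'$.

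For $p=2$ every operator satisfies (1.1) and (1.2), by the work of Malgrange [M] and Hörmander [H1], [H2]. Littman [L] showed that (1.2) fails for the wave operator when $n$ and $p$ are large. Kenig and Tomas [KT] studied the $L^p$ behavior of further second order operators, and Hörmander [H4] studied the local integrability of fundamental solutions of hypoelliptic operators. To our knowledge, the exponents for which (1.1) can be achieved for *all* operators on $\mathbb R^n$ have not been determined. We determine them for $1<p<\infty$, endpoints included.

**Theorem 1.1.** Let $1<p<\infty$. Every nonzero constant coefficient operator on $\mathbb R^n$ has an $L^p$ fundamental solution if and only if
$$\Big|\frac1p-\frac12\Big|\le\frac{3}{2n}.\tag{1.3}$$

Thus there is no restriction when $n\le3$, and for $n\ge4$ the range is the closed interval $\frac{2n}{n+3}\le p\le\frac{2n}{n-3}$. Our main tool, decoupling, loses a small power of the scale and cannot by itself reach an endpoint. We reach it by proving that the operators for which (1.3) is optimal form one explicit family, and that all others are separated from this family by a gap.

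**Definition 1.2.** $P$ is of *Schrödinger type* if, after a real linear change of variables,
$$P(\xi)=c\,\big(\xi_n+Q(\xi')+l(\xi')\big),\qquad \xi'=(\xi_1,\dots,\xi_{n-1}).$$
Here $c\ne0$, $Q$ is a real nondegenerate quadratic form of any signature, and $l$ is a complex affine function.

**Theorem 1.2.** Let $n\ge4$ and $1<p<\infty$.

**a)** If $P$ is of Schrödinger type, then $P(D)$ has an $L^p$ fundamental solution if and only if (1.3) holds. For $p>\frac{2n}{n-3}$ even (1.2) fails.

**b)** If $P$ is not of Schrödinger type, then $P(D)$ has an $L^p$ fundamental solution whenever
$$\Big|\frac1p-\frac12\Big|\le\beta_n:=\frac3{2n}+\frac1{30n^2}.\tag{1.4}$$

We call the situations of parts a) and b) case 1 and case 2. Case 2 rests on a multiplier estimate. We write $\|m\|_{M_p}$ for the norm of $m(D)$ on $L^p$. This norm is invariant under affine changes of the frequency variable, and it is at most $\|m\|_{M_1}$.

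**Definition 1.3.** $\Phi(\xi)$ denotes the vector of the real and imaginary parts of all derivatives $\partial^\alpha P(\xi)$ with $0\le|\alpha|\le\deg P$.

**Theorem 1.3.** Suppose that either

- $n\ge4$, $P$ is in case 2, and $\frac12-\frac1p=\beta_n$; or
- $n=3$ and $2\le p<\infty$.

Then there is an $\eta>0$ such that
$$\|F(\Phi/\mu)\|_{M_p}\le C\mu^{1-\eta},\qquad\mu\ge1.\tag{1.5}$$
The bound is uniform over bounded sets of smooth functions $F$ supported in $\{|y|\le2\}$.

**Proof of Theorems 1.2b) and 1.1 from Theorems 1.3 and 1.2a).** We use Hörmander's formula for a fundamental solution [H3, Theorem 7.3.10 and Lemma 7.3.12]. It has the form
$$E=\int_{\zeta\in\mathbb C^n,\ |\zeta|\le1}e^{ix\cdot\zeta}\,\mathcal F^{-1}\big[G_\zeta(\Phi)\big]\,d\zeta,\tag{1.6}$$
where $G_\zeta(y)$ is smooth in $(\zeta,y)$ for $y\ne0$ and homogeneous of degree $-1$ in $y$. Exponential factors are harmless on bounded sets, so (1.1) follows from a uniform bound for $\|G_\zeta(\Phi)\|_{M_p}$.

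Some component of $\Phi$ is a nonzero constant, so after multiplying $P$ by a constant we have $|\Phi|\ge1$. A dyadic partition of unity gives $G_\zeta(\Phi)=\sum\mu^{-1}F_\zeta(\Phi/\mu)$ over $\mu=1,2,4,\dots$. By (1.5) this series converges in $M_p$.

This proves Theorem 1.2b), and Theorem 1.1 for $n=3$. For $n\le2$, one gets (1.5) by regarding $P$ as a polynomial in three variables. For $n\ge4$, Theorem 1.1 follows from Theorem 1.2. ∎

**Comment 1.** The gap in (1.4) does not depend on the order of $P$. The constant $\frac1{30}$ has not been optimized, but the size $n^{-2}$ is correct. Indeed, a Schrödinger operator in $n-1$ variables, viewed on $\mathbb R^n$, is in case 2. The example in section 3, multiplied by a cutoff in the extra variable, shows that it has no $L^p$ fundamental solution when $|\frac1p-\frac12|>\frac3{2(n-1)}$.

**Comment 2.** For $n\ge4$ and $2\le p<\infty$, it follows that (1.2) holds for all operators exactly when $p\le\frac{2n}{n-3}$. For $p<2$, condition (1.3) is sufficient for (1.2), but we do not claim that it is necessary.

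The multiplier in (1.5) lives on a thin semialgebraic set, which may be very degenerate. We cut this set repeatedly into convex pieces, changing affine coordinates after each cut. The cost of a cut is measured with the decoupling theorem of Bourgain and Demeter [BD], and is compared with the decrease of an affine invariant. At the endpoint of (1.3) every cut gives a gain, with one exception: a cut along a hypersurface of nonzero Gaussian curvature breaks even. In case 2 an algebraic obstruction excludes such hypersurfaces during a definite fraction of the process, and this produces the gap.

Treating the degenerate locus of a surface first, as a problem of lower dimension, is an idea we take from Li and Yang [LY1], [LY2].

From now on $2\le p<\infty$ and $\beta=\frac12-\frac1p$. The letters $C$ and $c$ denote positive constants, which may depend on $P$ and $p$ and may change from line to line.

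## 2. Some lemmas on multipliers and ruled manifolds

For an integer $r\ge1$ put
$$e(r)=\max\big(r\beta,\ 2\beta(r+1)-1\big).\tag{2.1}$$
We use the following theorem [BD, Theorem 1.1 and its interpolation with $p=2$]. Let $Q$ be a nondegenerate quadratic form on $\mathbb R^r$. Let the functions $g_j$ have Fourier supports in the $CL^{-2}$-neighborhood of the graph of $Q$, over boundedly overlapping cubes of side $C/L$ in a bounded set. Then
$$\Big\|\sum g_j\Big\|_p\le C_\epsilon L^{e(r)+\epsilon}\Big(\sum\|g_j\|_p^p\Big)^{1/p}.\tag{2.2}$$
By Fubini's theorem the $g_j$ may depend on further variables. By diagonalization the constant is uniform over compact sets of nondegenerate forms.

**Lemma 2.1.** Let $s\in\mathbb R^r$ be part of an affine coordinate system, and let $m$ be supported in $|s|\le C$. Put $m_j=m\,\zeta(Ls-j)$ for $j\in\mathbb Z^r$, where $L\ge1$, $\zeta\in C_c^\infty$ and $\sum_j\zeta(\cdot-j)=1$.

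**a)** $\|m\|_{M_p}\le CL^{2r\beta}\max_j\|m_j\|_{M_p}$.

**b)** If $\tau$ is a further coordinate and $m$ is supported in $|\tau-Q(s)|\le CL^{-2}$, then $\|m\|_{M_p}\le C_\epsilon L^{e(r)+\epsilon}\max_j\|m_j\|_{M_p}$.

**Proof.** Take $\tilde\zeta\in C_c^\infty$ equal to 1 on the support of $\zeta$, and let $T_j$ have multiplier $\tilde\zeta(Ls-j)$. Interpolation between $p=2$ and $p=\infty$ gives
$$\Big(\sum\|T_jf\|_p^p\Big)^{1/p}\le C\|f\|_p,\qquad\Big\|\sum T_jg_j\Big\|_p\le C\Big(\sum\|g_j\|_p^{p'}\Big)^{1/p'}.$$
We have $m(D)f=\sum g_j$ with $g_j=m_j(D)T_jf=T_jg_j$. Part a) follows from these two inequalities and Hölder's inequality. Part b) follows from the first one and (2.2). ∎

Let $Z\subset\mathbb R^k$ be an analytic manifold of dimension $z$. Its *rank* at a point is the largest rank of its second fundamental form in a normal direction. A manifold of rank 0 is locally affine. For positive rank we need the following classical fact (compare [HN]).

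**Lemma 2.2.** Suppose $Z$ has constant rank $r\ge1$. Near any point of $Z$ there are affine coordinates
$$(u,s,\tau,w)\in\mathbb R^{z-r}\times\mathbb R^r\times\mathbb R\times\mathbb R^{k-z-1},$$
centered at that point, with the following properties. The manifold $Z$ is the graph $\tau=\phi(u,s)$, $w=\psi(u,s)$, and $\nabla_s^2\phi$ is nonsingular. The $(u,s)$-space is smoothly foliated by affine leaves $s=\lambda_\sigma(u)=\sigma+b(\sigma)u$. On each leaf $\nabla\phi$ is constant and $\psi$ is affine.

**Proof.** Write $Z$ as a graph over its tangent space, with variable $x=(u,s)$. Take $\tau$ in a normal direction of rank $r$, and let $u$ run over the kernel of $\nabla^2\phi(0)$. Then the map $\nabla\phi$ has constant rank $r$ near 0.

The function $g=x\cdot\nabla\phi-\phi$ satisfies $dg=x\cdot d(\nabla\phi)$. Hence $g=G(\nabla\phi)$ for a function $G$ on the image manifold of $\nabla\phi$, and $x\cdot\eta=dG(\eta)$ for all $\eta$ tangent to that manifold at $\nabla\phi(x)$. On a level set of $\nabla\phi$ these are $r$ independent affine equations for $x$. So the level sets are affine, with direction $\ker\nabla^2\phi$.

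Finally, $\nabla^2(\phi+t\psi_j)$ has rank at most $r$ for all $t$. Expanding its Schur complement to first order in $t$ shows that the form $\nabla^2\psi_j$ vanishes on $\ker\nabla^2\phi$. So $\psi$ is affine on the leaves. ∎

Fix a small $\rho_0>0$. Let $a_0$ and $h$ be bump functions equal to 1 near the origin, with $a_0$ supported in $|(u,s)|\le\rho_0$. For large $K$ define
$$\kappa_K=a_0(u,s)\,h\big(K^2(\tau-\phi),\,K(w-\psi)\big).\tag{2.3}$$
Let $l_\sigma$ be the affine function tangent to $\phi$ along the leaf $\sigma$. A *plank* is a parallelepiped
$$|u|\le\rho_0,\quad|s-\lambda_\sigma(u)|\le\frac CK,\quad|\tau-l_\sigma(u,s)|\le\frac C{K^2},\quad|w-\psi(u,\lambda_\sigma(u))|\le\frac CK,$$
where $|\sigma|\le2\rho_0$. A *cap* is defined in the same way, with $|u-u_0|\le C/K$ in place of the first condition, where $|u_0|\le2\rho_0$. In these definitions we use maximum norms.

**Lemma 2.3.** Let $m$ be a multiplier on $\mathbb R^k\times\mathbb R^{n-k}$. For each plank or cap $\Pi$, let $m_\Pi$ be a multiplier equal to $m$ on $\Pi\times\mathbb R^{n-k}$. Then for every $\epsilon>0$,
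$$\|m\kappa_K\|_{M_p}\le CK^{e(r)+\epsilon}\sup_{\text{planks}}\|m_\Pi\|_{M_p},\tag{2.4a}$$
$$\|m\kappa_K\|_{M_p}\le CK^{e(r)+2\beta(z-r)+\epsilon}\sup_{\text{caps}}\|m_\Pi\|_{M_p}.\tag{2.4b}$$
The constants do not depend on $m$ or $K$.

**Proof.** We use the iteration of Pramanik and Seeger [PS]. Let $L=K^{1/J}$, where $J$ is a large fixed integer. Cut the $(u,s)$-space smoothly into cubes of side $L^{-2}$. By the triangle inequality this costs a factor $CL^{2z}$.

Suppose that a piece is supported where
$$|u-u_0|\le CL^{-2},\qquad|s-\lambda_\sigma(u)|\le CL^{-j},\tag{2.5}$$
with $2\le j<J$. The initial pieces satisfy this with $j=2$. The function $\phi-l_\sigma$ vanishes to second order on the leaf, and $K^{-2}\le L^{-2j-2}$. So on the support of the piece
$$\tau-l_\sigma=Q\big(s-\lambda_\sigma(u)\big)+O(L^{-2j-2}),\qquad Q=\tfrac12\nabla_s^2\phi(u_0,\lambda_\sigma(u_0)).$$
Apply Lemma 2.1b) in the coordinates $L^j(s-\lambda_\sigma(u))$ and $L^{2j}(\tau-l_\sigma)$. Each new piece lies in a set $|s-\lambda_\sigma(u)-s_1|\le CL^{-j-1}$ with $|s_1|\le CL^{-j}$.

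On the range of $u$ in (2.5), the leaf through $(u_0,\lambda_\sigma(u_0)+s_1)$ differs from $\lambda_\sigma(u)+s_1$ by $O(L^{-j}L^{-2})$. So the new piece satisfies (2.5) for this leaf, with $j+1$ in place of $j$. We reach $j=J$ at a total cost $CL^{2z}K^{e(r)+\epsilon/2}$, which is at most $CK^{e(r)+\epsilon}$ if $J$ is large.

A final piece has the form $m\kappa_K\omega$, where $\|\omega\|_{M_1}\le C$ and $\kappa_K\omega$ is supported in a plank $\Pi$. In affine coordinates making $\Pi$ a unit cube, $K^2(\tau-\phi)$ and $K(w-\psi)$ have bounded derivatives of all orders. Hence $\|\kappa_K\omega\|_{M_1}\le C$. Since $m\kappa_K\omega=m_\Pi\kappa_K\omega$, this gives (2.4a). For (2.4b), first apply Lemma 2.1a) in the variable $u$ to each final piece. ∎

## 3. Case 1 proofs

Here we prove Theorem 1.2a). A complex translation of $\xi$ removes the term $l$ in Definition 1.2. This conjugates $P(D)$ by an exponential, and affects neither (1.1) nor (1.2). So we may take
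$$P(D)=D_t+Q(D_x),\qquad x\in\mathbb R^k,\quad k=n-1\ge3.$$

**Sufficiency.** It is enough to treat $p=\frac{2n}{n-3}=\frac{2(k+1)}{k-2}$. For a single frequency the argument is the localization argument of Fefferman and Stein [F]. Related endpoint estimates for the propagator are proved in [RS]. We use the fundamental solution given by
$$E*f(t)=i\int_{-\infty}^te^{-i(t-t')Q(D)}f(t')\,dt'.$$
Let $f$ be supported in $|x|,|t|\le T$. Let $f=\sum f_\lambda$, $\lambda=1,2,4,\dots$, be its inhomogeneous Littlewood–Paley decomposition in $x$. For a large constant $C_0\ge2T$ put
$$v_\lambda(t)=i\int_{t-C_0/\lambda}^te^{-i(t-t')Q(D)}f_\lambda(t')\,dt'.$$
For $\lambda\ge2$ we have $|\nabla Q|\ge c\lambda$ at frequency $\lambda$. So integration by parts shows that the kernel of the localized propagator is $O(\lambda^{-N})$, for every $N$, when $|x-x'|\le2T$ and $t-t'\ge C_0/\lambda$. Therefore $|E*f-\sum v_\lambda|\le C\|f\|_1$ on $|x|,|t|\le T$.

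Define $q$ by $\frac2p+\frac kq=\frac k2$. For our value of $p$,
$$\alpha:=\frac kq-\frac kp=1-\frac1p>0.$$
The Strichartz inequality states that $\|e^{-itQ(D)}g\|_{L^p_tL^q_x}\le C\|g\|_2$. It holds for every signature of $Q$, since it follows from the dispersive bound $C|t|^{-k/2}$ (see [KeT]). If $I$ is an interval of length $C_0/\lambda$, the inequalities of Minkowski and Hölder give
$$\|v_\lambda\|_{L^p(I;L^q)}\le C\int_{3I}\|f_\lambda(t')\|_2\,dt'\le C\lambda^{-\alpha}\|f_\lambda\|_{L^p(3I;L^2)}.\tag{3.1}$$
Sum the $p$th powers over $I$, and use the embedding $B^\alpha_{q,p}(\mathbb R^k)\subset L^p(\mathbb R^k)$ of [Fr]. This gives
$$\Big\|\sum v_\lambda\Big\|_p^p\le C\int\sum\lambda^{\alpha p}\|v_\lambda(t)\|_q^p\,dt\le C\int\sum\|f_\lambda(t)\|_2^p\,dt\le C\int\|f(t)\|_2^p\,dt.$$
The last integral is at most $C\|f\|_p^p$, because $f$ has bounded support. This proves (1.1).

**Necessity.** We use a standard focusing example. Let
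$$w(x,t)=\int e^{i(x\cdot\xi-tQ(\xi))}a(\xi)\,d\xi,\qquad a\in C_c^\infty,\quad\int a=1.$$
Then $P(D)w=0$, and stationary phase gives $|w|+|\nabla w|\le C(1+|x|+|t|)^{-k/2}$. Let $\chi$ be a bump function equal to 1 near the origin, and put $u=\chi(x,\lambda t)\,w(\lambda x,\lambda^2t)$. Since $w(0)=1$, we have $\|u\|_p\ge c\lambda^{-(k+2)/p}$.

In each term of $P(D)u$ some derivative falls on $\chi$. So $P(D)u$ is $O(\lambda^{1-k/2})$ and is supported in a set of measure $C/\lambda$. Letting $\lambda\to\infty$ in (1.2) gives
$$-\frac{k+2}p\le1-\frac k2-\frac1p,$$
which says that $p\le\frac{2n}{n-3}$. Duality excludes (1.1) for $p<\frac{2n}{n+3}$. ∎

## 4. Case 2 proofs

This section and the next prove Theorem 1.3. The case $n=3$ is treated along with case 2. If $\deg P\le1$, then $\Phi$ is affine and the left side of (1.5) is bounded. So we assume that $d=\deg P\ge2$.

We may also assume that $\Phi$ is not constant in any direction. Otherwise, choose coordinates in which the variables $\xi''$ parametrize all such directions, append $\xi''$ to $\Phi$, and multiply $F$ by a bump function in the new components. A bound for $F(\Phi/\mu)h(\xi''/\mu)$ implies the same bound for $F(\Phi/\mu)$, by dilating $\xi''$ and passing to the limit. We now allow $F$ to be supported in $|y|\le3$.

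Let $\mathcal V$ be the real span of the components of $\Phi$. It is closed under differentiation, so $\partial_i\Phi=A_i\Phi$ for constant matrices $A_i$.

The *discriminant* of a polynomial $q$ of degree at most 2 is the determinant of the quadratic form $\xi_0^2\,q(\xi/\xi_0)$ in $n+1$ variables. We call $q$ *singular* if its discriminant is zero. This property is preserved by affine changes of variables and by limits. The next lemma is proved in section 6.

**Lemma 4.1.**

**a)** In suitable linear coordinates, $\mathcal V$ contains polynomials $u_j=\xi_j-q_j(\xi_1,\dots,\xi_{j-1})$ for $j=1,\dots,n$.

**b)** In case 2, the complex span of $\mathcal V$ contains a singular polynomial of degree exactly 2.

**c)** A nonzero singular polynomial cannot vanish on a piece of a hypersurface in $\mathbb R^n$ with nonzero Gaussian curvature.

We use the coordinates of part a). For dyadic $\ell$ put
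$$\Psi=(\Psi_0,\dots,\Psi_d),\qquad\Psi_j=\ell^j\partial_n^j\Phi/\mu.$$
Write $y=(y_0,y')$ for the corresponding variables. Let $h(y')$ be smooth, equal to 1 for $|y'|\le1$ and to 0 for $|y'|\ge2$. Define
$$m=F(\Psi_0)\big(h(\Psi_1,\dots,\Psi_d)-h(2\Psi_1,\dots,2^d\Psi_d)\big).\tag{4.1}$$
We have $|\partial_n^j\Phi|\le C|\Phi|$, and $|\partial_n\Phi|\ge c$ because $\partial_nu_n=1$. So the sum of (4.1) over dyadic $\ell\in[c,C\mu]$ telescopes to $F(\Phi/\mu)$. There are $O(\log2\mu)$ terms, and it suffices to prove (1.5) for each $m$.

The multiplier $m$ is a smooth function of $\Psi$, and that function is supported in a fixed compact subset of
$$U=\{|y_0|<4,\ \ 2^{-d-1}<|y'|<4\}.$$
Put $S=\Psi^{-1}(U)$. Since $\partial_i\Psi_j=A_i\Psi_j$ and $\partial_n\Psi_j=\Psi_{j+1}/\ell$, where $\Psi_{d+1}=0$, we have
$$|\nabla\Psi|\le C,\qquad|\partial_n\Psi|\le C/\ell\qquad\text{on }S.\tag{4.2}$$
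At each point of $S$, some component of $\Psi$ is bounded by 4 and has $\xi_n$-derivative of modulus at least $c/\ell$. The components are polynomials of bounded degree, so $S$ meets each line parallel to the $\xi_n$-axis in measure at most $C\ell$. Also $|u_j|\le C\mu$ on $S$. Therefore
$$|S|\le C\mu^{n-1}\ell,\qquad S\subset\{|\xi|\le C\mu^C\}.\tag{4.3}$$

Now let $B$ be an ellipsoid. We write $tB$ for its dilate about its center, and $B^\circ$ for the polar body of its translate centered at 0. Let $\chi_B$ be a fixed radial bump function, transported affinely so that it equals 1 on $B$ and is supported in $2B$.

Let $X(B)$ be the convex hull of $B^\circ$ and of the vectors $\pm\nabla\psi(\xi)$, where $\psi$ is a scalar component of $\Psi$ and $\xi\in S\cap3B$. Define
$$N(B)=\|m\chi_B\|_{M_p},\qquad W(B)=|S\cap3B|\,|X(B)|,\qquad H(B)=|B|\,|X(B)|.\tag{4.4}$$
These three quantities are affine invariant. We consider only ellipsoids for which $S\cap3B$ is nonempty, since otherwise $N(B)=0$.

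Section 5 will show that the cuts of Lemma 2.3 cost a factor $K^{b+\epsilon}$ and reduce $W$ by a factor $K^{-g}$, where
$$\text{planks:}\quad b=e(r),\qquad g=z;\tag{4.5a}$$
$$\text{caps:}\quad b=e(r)+2\beta(z-r),\qquad g=\begin{cases}2z,&z<n-1,\\3z-r,&z=n-1.\end{cases}\tag{4.5b}$$

**Lemma 4.2.** Under the hypotheses of Theorem 1.3 there are numbers $0<\gamma'\le\gamma$ with
$$\Big(\frac n2-1\Big)\gamma'+\frac n2\,\gamma<1\tag{4.6}$$
and with the following properties. For $r=z=n-1$, caps satisfy $b<\gamma g$. For all other pairs $1\le r\le z\le n-1$, either planks or caps satisfy $b<\gamma'g$. If $n=3$, one can take $\gamma'=\gamma$.

**Proof.** If $n=3$, then $\beta<\frac12$ implies $b<z\le g/2$ for caps. Take $\gamma=\gamma'$ slightly below $\frac12$.

Let $n\ge4$, and first take $\beta=\frac3{2n}$. There are three possibilities.

1. If $e(r)=r\beta$ and $3r<2z$, planks give $b/g<1/n$.
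2. If $e(r)=r\beta$ and $3r\ge2z$, caps give $b=(2z-r)\beta\le2z/n$, so $b/g\le1/n$.
3. Otherwise caps give $b=\frac{3(z+1)}n-1$, and
$$\frac1{n-1}-\frac b{2z}=\frac{(n-3)(n-1-z)}{2zn(n-1)}.$$

For $z\le n-2$ the last expression is at least $\frac1{4n(n-1)}$. For $z=n-1$ the third possibility has $b=2$. Then $b/g\le\frac2{2n-1}$ if $r<z$, and $b/g=\frac1{n-1}$ if $r=z$. Thus, apart from the pair $r=z=n-1$, we always achieve
$$\frac bg\le\frac1{n-1}-\frac1{4n(n-1)}.$$

Raising $\beta$ by $\delta=\frac1{30n^2}$ raises each chosen ratio by at most $2\delta$. Put $\gamma=\frac1{n-1}+3\delta$ and $\gamma'=\gamma-\frac1{4n(n-1)}$. The left side of (4.6) is then
$$1+\frac{n-1}{10n^2}-\frac{n-2}{8n(n-1)},$$
which is less than 1 because $n(n-2)>4$. ∎

Define the increasing function
$$\Theta(W)=W^{\gamma'}\min(W,\mu^{n/2})^{\gamma-\gamma'}.\tag{4.7}$$

**Theorem 4.3.** For every $\epsilon>0$ there is a constant $C_\epsilon$, independent of $\mu$, $\ell$, $B$ and of $F$ in a bounded set, such that
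$$N(B)\le C_\epsilon\,\Theta(W(B))\,H(B)^\epsilon.\tag{4.8}$$

**Proof of Theorem 1.3 from Theorem 4.3.** Let $B$ be a ball of radius $C\mu^C\ge\ell$ containing $S$, so that $N(B)=\|m\|_{M_p}$. By (4.2), $|X(B)|\le C/\ell$. So (4.3) gives $W(B)\le C\mu^{n-1}$ and $H(B)\le C\mu^C$. Hence $\Theta(W(B))\le C\mu^{\sigma}$, where $\sigma<1$ is the left side of (4.6). Taking $\epsilon$ small gives (1.5). ∎

## 5. Proof of Theorem 4.3

We argue by compactness. A sequence of nearly worst ellipsoids will have a limiting shape, which can be stratified by the manifolds of section 2.

Below, *definable* means definable in the o-minimal structure $\mathbb R_{\rm an,exp}$. We use the following facts.

**(O1)** Analytic cell decomposition, the monotonicity theorem, definable choice and uniform finiteness hold in this structure ([D], [DM]).

**(O2)** The volume of the members of a bounded semialgebraic family is a definable function of the parameters ([CLR]).

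**(O3)** If $g(t,x)$ is definable and the functions $g(t_i,\cdot)$ are pointwise bounded, then their limit along an ultrafilter is definable. This follows from the theorem of Marker and Steinhorn [MS] that all types over the reals in an o-minimal structure are definable.

**The limiting objects.** Let $\Lambda(T)$ be the supremum of $N(B)/(\Theta(W(B))H(B)^\epsilon)$ over all data with $H(B)\le T$.

We first check that $\Lambda(T)$ is finite. Make $B$ the unit ball. Then $X(B)$ contains the unit ball and has volume at most $CT$, so $|\nabla\Psi|\le CT$ on $S\cap3B$. If $m\chi_B$ is nonzero at some point, it follows that a ball of radius $c_T$ about that point lies in $S\cap3B$. Hence $W(B)\ge c_T$. Also $\Psi$ is bounded on that ball, so its coefficients are bounded and $N(B)\le C_T$. Since $H(B)\ge c$, finiteness follows.

Suppose that $\Lambda(T)\to\infty$. For each integer $i$ choose data with $H(B_i)\le i$ and
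$$N(B_i)\ge\tfrac34\,M_i,\qquad M_i:=\Lambda(i)\,\Theta(W(B_i))\,H(B_i)^\epsilon.\tag{5.1}$$
Then $H(B_i)\to\infty$. We fix a nonprincipal ultrafilter. Limits in $i$ are taken along it, and "for most $i$" means for a set of indices belonging to it. We usually omit the index $i$. Constants may now depend on the sequence, but not on $i$.

Make $B$ the unit ball. By John's theorem, after a rotation $X(B)$ is comparable to $\prod[-R_j,R_j]$, where $R_1\ge\dots\ge R_n\ge c$ and $R_1\to\infty$. Let $k$ be the number of indices $j$ with $\lim R_j/R_1>0$, and put $R_{n+1}=0$. Write $\xi=(x,y)\in\mathbb R^k\times\mathbb R^{n-k}$, $\pi(\xi)=x$ and $S_i=S\cap3B$. Define
$$\Gamma=\{a\in\mathbb R^k:\ \lim{\rm dist}(a,\pi S_i)=0\}.$$
For $a\in\Gamma$, $\rho>0$ and $v\in\mathbb R^k$, define
$$\nu(a,\rho)=\lim\frac{|S_i\cap\{|x-a|<\rho\}|}{|S_i|},\qquad\omega(a,\rho,v)=\lim\frac1{R_1}\sup_{S_i\cap\{|x-a|<\rho\}}|v\cdot\nabla_x\Psi|.$$
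By (O2) and (O3), $\Gamma$, $\nu$ and $\omega$ are definable. The set $\Gamma$ is compact, and any neighborhood of it contains $\pi S_i$ for most $i$. Also $\nu\le1$ and $\omega\le C|v|$.

The second estimate in the next lemma is an analogue of Verdier's regularity condition [V].

**Lemma 5.1.** Let $Z\subset\Gamma$ be a definable analytic manifold of dimension $z$. Outside a definable subset of smaller dimension one has, locally uniformly in $a\in Z$,
$$\nu(a,\rho)\le C\rho^z,\qquad\omega(a,\rho,v)\le C\rho|v|\qquad(0<\rho\le1,\ v\in T_aZ).\tag{5.2}$$

**Proof.** We may assume that $z\ge1$. Let $\omega(a,\rho)$ be the maximum of $\omega(a,\rho,v)$ over unit vectors $v\in T_aZ$. By (O1), the ratios $\nu/\rho^z$ and $\omega/\rho$ have limits in $[0,\infty]$ as $\rho\to0$. Where both limits are finite, the suprema of these ratios over $\rho\le1$ are finite definable functions of $a$. They are therefore continuous off a set of smaller dimension. So it suffices to show that neither limit is infinite on a whole coordinate cube $\Delta\subset Z$.

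Let $\nu_\infty$ be the weak limit of the projections to $\mathbb R^k$ of the normalized Lebesgue measures on $S_i$. Then $\nu(a,\rho)\le\nu_\infty\{|x-a|\le\rho\}$, so $\int_\Delta\nu(a,\rho)\,da\le C\rho^z$. By Fatou's lemma the first limit is finite almost everywhere.

Suppose that the second limit is infinite on $\Delta$. Given $M$, choose $\rho$ so that the set $G=\{a\in\Delta:\omega(a,\rho)>M\rho\}$ has at least half the measure of $\Delta$. Apply the definition of $\omega$ at the points of a finite $\rho$-net in $G$, and use that $T_aZ$ is a Lipschitz function of $a$. We find that for most $i$, each $a\in G$ admits a point $(x(a),y(a))\in S_i$ and a unit vector $v\in T_aZ$ with
$$|x(a)-a|\le2\rho,\qquad|v\cdot\nabla_x\Psi(x(a),y(a))|>(M-C)\rho R_1.\tag{5.3}$$

Choose these points definably, uniformly in $M$, $\rho$, $R_1$ and the coefficients of $\Psi$. The three maps
$$\frac{x(a)-a}{\rho},\qquad y(a),\qquad\Psi(x(a),y(a))$$
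are bounded by a constant and are $C^1$ near almost every point of $G$. On each coordinate line their components have a bounded number of intervals of monotonicity. So their gradients have bounded integrals over $G$. Hence at some point of $G$ all three gradients are at most $C$, where $C$ is independent of $M$, $\rho$ and $i$.

At that point the chain rule gives, for every unit vector $v\in T_aZ$,
$$|v\cdot\nabla_x\Psi|\le C(1+\rho R_1+R_{k+1}).$$
Compare this with (5.3), divide by $\rho R_1$, and take the limit in $i$. We get $M\le C$, which is false for large $M$. ∎

By (O1) and Lemma 5.1 there are compact definable sets
$$\Gamma=\Gamma_k\supset\Gamma_{k-1}\supset\dots\supset\Gamma_0\supset\Gamma_{-1}=\emptyset$$
with the following property. Each $Z_z=\Gamma_z\setminus\Gamma_{z-1}$ is either empty or an analytic manifold of dimension $z$, with locally constant rank, on which (5.2) holds locally uniformly. To construct them, work downward in $z$, and let $\Gamma_{z-1}$ be the closure of the union of the exceptional subsets of $\Gamma_z$.

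The next lemma is where we use that $P$ is not of Schrödinger type.

**Lemma 5.2.** In case 2, if $Z_{n-1}$ has a point of rank $n-1$, then $W(B)\le C\mu^{n/2}$ for most $i$.

**Proof.** The hypothesis forces $k=n$. So $X(B)\supset cR_1B^\circ$ and $W(B)\le CR_1^n$. If the conclusion fails, then $\lim R_1^2/\mu=\infty$.

Let $t$ be the shortest semiaxis of $B$ in the coordinates of section 4. In those coordinates $X(B)$ contains a vector of length $cR_1/t$. By (4.2), it lies in the ball of radius $\max(C,1/t)$. Since $R_1\to\infty$, we get $t\ge cR_1$.

Let $q$ be the polynomial of Lemma 4.1b). It has degree 2, so $\sup_B|q|\ge ct^2\ge cR_1^2$. On the other hand, $|q|\le C\mu$ on $S$. So in the coordinates where $B$ is the unit ball, $q/\sup_B|q|$ converges to a nonzero singular polynomial that vanishes on $\Gamma$. This contradicts Lemma 4.1c). ∎

**Lemma 5.3.** Every point of $Z_z$ has a neighborhood $V$ in $Z_z$ with the following property. For each $\eta>0$ there is a function $\kappa\in C_c^\infty(\mathbb R^k)$, equal to 1 on an open subset of $\mathbb R^k$ containing $V$, such that for most $i$
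$$\|m\,\chi_B\,\kappa(x)\|_{M_p}\le\eta M_i.\tag{5.4}$$

**Proof.** Let $r$ be the rank near the given point. If $r\ge1$, take $\kappa=\kappa_K$ from (2.3). If $r=0$, then $Z_z$ is locally the set $\{w=0\}$ in affine coordinates $(u,w)$. In that case take $\kappa=a_0(u)h(Kw)$, which is supported in the single plank $|u|\le\rho_0$, $|w|\le C/K$. In both cases $V$ can be chosen independently of $K$. The constants below do not depend on $K$.

Decompose $m\chi_B$ by a fixed partition of unity in $y$, subordinate to small cubes $I$. For a plank or cap $\Pi$, let $\theta$ be the smallest ellipsoid containing $\Pi\times I$. It lies in the $\sqrt n$-fold dilate of $\Pi\times I$.

We take $\rho_0$ and the cubes small, and $K$ large. Then $3\theta\subset3B$ whenever $\theta$ meets $2B$, and all points of $Z_z$ used below lie in a compact set on which (5.2) is uniform. By using a finite net, we see that for most $i$ the bounds (5.2) hold for $S_i$ and $\Psi$ themselves, at all these points and at the radii $CK^{-1}$ and $CK^{-2}$.

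Suppose that $Y\subset\mathbb R^k$ is a symmetric convex body containing a ball of radius $cK^{-2}$. Suppose also that it contains the $x$-gradients of the components of $\Psi/R_1$ on $S\cap3\theta$. Since $R_1\to\infty$, for most $i$ we then have
$$X(\theta)\subset R_1Y\times\prod_{j>k}[-CR_j,CR_j],\qquad\text{so}\qquad|X(\theta)|\le C|Y|\,|X(B)|.\tag{5.5}$$
We can always take $Y$ inside a ball of radius $C$. We now use (5.2) to shrink it.

*Planks.* The projection of $3\theta$ lies within $C/K$ of an affine piece of $Z_z$. Let $\mathcal L$ be the direction space of this piece; it has dimension $z-r$. Covering the piece by $CK^{z-r}$ balls of radius $C/K$ gives $|S\cap3\theta|\le CK^{-r}|S_i|$. We may take $Y$ of width $C/K$ along $\mathcal L$, so $|Y|\le CK^{-(z-r)}$.

*Caps.* The projection of $3\theta$ lies within $C/K$ of a point $a$ of this affine piece. So $|S\cap3\theta|\le CK^{-z}|S_i|$. We may take $Y$ of width $C/K$ along $T_aZ_z$, so $|Y|\le CK^{-z}$.

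*Caps with $z=n-1$.* Here there is no variable $w$. So each point of $3\theta$ is within $CK^{-2}$ of a point $a'\in Z_z$ with $|a'-a|\le C/K$. The directions in $\mathcal L$ correspond to the kernel of $\nabla^2\phi$ at $a$, so they make an angle $O(K^{-2})$ with $T_{a'}Z_z$. We may therefore also take $Y$ of width $CK^{-2}$ along $\mathcal L$. This gives $|Y|\le CK^{-r-2(z-r)}$.

In all cases (5.5) yields
$$W(\theta)\le CK^{-g}W(B),\qquad H(\theta)\le C|\Pi|\,|Y|\,H(B)\le CK^{-1}H(B).\tag{5.6}$$
Here $g$ is given by (4.5), and $g=z$ when $r=0$. For large $K$ we have $H(\theta)\le i$, and so
$$N(\theta)\le\Lambda(i)\,\Theta(W(\theta))\,H(\theta)^\epsilon.\tag{5.7}$$

If $r=0$, then $\|\kappa\|_{M_1}\le C$. By (5.6) and (5.7), the left side of (5.4) is at most $C\sup N(\theta)\le CK^{-\epsilon}M_i$.

If $r\ge1$, use the cut selected in Lemma 4.2. Apply Lemma 2.3 to each piece of $m\chi_B$, taking for $m_\Pi$ the product of that piece with $\chi_\theta$. For any $\epsilon'>0$, the left side of (5.4) is at most
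$$CK^{b+\epsilon'}\,\frac{\Theta(CK^{-g}W(B))}{\Theta(W(B))}\,M_i.$$
By (4.7) the quotient is always at most $CK^{-\gamma'g}$. If $r=z=n-1$, it is at most $CK^{-\gamma g}$. In case 2 this follows from Lemma 5.2, and for $n=3$ it holds because $\gamma=\gamma'$. By Lemma 4.2, the total power of $K$ is negative when $\epsilon'$ is small.

So in every case (5.4) holds once $K$ is large enough. ∎

**End of the proof.** We choose finitely many cutoffs $\kappa_1,\kappa_2,\dots$ in order, working upward in the dimension $z$.

Suppose that the open set $O$ on which one of the chosen cutoffs is locally equal to 1 contains $\Gamma_{z-1}$. Then $\Gamma_z\setminus O$ is a compact subset of $Z_z$. Cover it by finitely many neighborhoods $V$ from Lemma 5.3. For each of them in turn, choose the next cutoff $\kappa_j$ by that lemma, with
$$\eta=2^{-j-1}\prod_{j'<j}\big(1+\|\kappa_{j'}\|_{M_1}\big)^{-1}.$$
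After the stage $z=k$, the product $\prod(1-\kappa_j)$ vanishes near $\Gamma$. Hence it vanishes on $\pi S_i$ for most $i$. For most $i$ we therefore have
$$m\chi_B=\sum_jm\chi_B\,\kappa_j\prod_{j'<j}(1-\kappa_{j'}),\qquad N(B)\le\sum_j2^{-j-1}M_i\le\tfrac12M_i.$$
This contradicts (5.1). So $\Lambda$ is bounded, which is Theorem 4.3. ∎

## 6. Triangular coordinates and singular quadrics

It remains to prove Lemma 4.1. Part a) is a form of the standard parametrization of the orbits of a unipotent group [Pu].

**Proof of Lemma 4.1a).** Refine the filtration of $\mathcal V$ by degree to a complete flag $0=\mathcal V_0\subset\mathcal V_1\subset\dots\subset\mathcal V$. Every first order derivative maps $\mathcal V_{i+1}$ into $\mathcal V_i$. Let
$$N_i=\{v\in\mathbb R^n:\ \partial_vf=0\text{ for all }f\in\mathcal V_i\}.$$
These spaces decrease from $\mathbb R^n$ to $0$.

If $f\in\mathcal V_{i+1}$ and $v\in N_i$, then $\partial_w\partial_vf=\partial_v\partial_wf=0$ for all $w$. So $\partial_vf$ is a constant. Hence $N_{i+1}$ has codimension at most one in $N_i$.

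Choose coordinates in which the distinct spaces $N_i$ are the spaces $\{\xi_1=\dots=\xi_j=0\}$. At the $j$th drop in dimension we obtain an $f\in\mathcal V$ which is independent of $\xi_{j+1},\dots,\xi_n$, and for which $\partial_jf$ is a nonzero constant. A multiple of $f$ is the required $u_j$. ∎

**Proof of Lemma 4.1b).** The complex span $\mathcal V_{\mathbb C}$ contains the constants and some polynomial of degree exactly 2. Suppose that none of its elements of degree 2 is singular. We show that $P$ is of Schrödinger type.

The discriminant has a nontrivial zero on every two-dimensional complex space of polynomials of degree at most 2. So the quadratic parts of the elements of degree 2 are all multiples of one form $Q$, which we may take to be real.

For $q$ with quadratic part $Q$ we have ${\rm disc}(q+t)={\rm disc}(q)+t\det Q$. This never vanishes, so $\det Q=0$. Adding a row and a column to a matrix raises its rank by at most 2, so $Q$ has rank exactly $n-1$.

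If $\deg P\ge3$, then $\mathcal V$ contains a polynomial of degree 3. All first derivatives of its cubic part are multiples of $Q$. So this cubic part depends on only one linear form, and $Q$ has rank 1. This is impossible, so $\deg P=2$.

In suitable real coordinates we now have $P=c\,(Q(\xi')+a\xi_n+l(\xi'))$. Here $a\ne0$ because $P$ is not singular. The derivatives of $P$ span all affine functions of $\xi'$. So $\mathcal V_{\mathbb C}$ contains $Q+a\xi_n$ and its conjugate $Q+\bar a\xi_n$. If $a$ were not real, it would contain the singular polynomial $Q(\xi')$. Hence $a$ is real, and rescaling $\xi_n$ shows that $P$ is of Schrödinger type. ∎

**Proof of Lemma 4.1c).** In affine coordinates the hypersurface is $x_n=Q(x')+O(|x'|^3)$, with $Q$ nondegenerate. Let $q\ne0$ have degree at most 2 and vanish on it. Comparing the terms of order at most 2 in $x'$ gives
$$q=t\,\big(x_n-Q(x')\big)+x_n\,l(x),$$
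with $t\in\mathbb C$ and $l$ linear. No open piece of the hypersurface lies in a hyperplane, so $t=0$ would force $l=0$. Hence $t\ne0$. The discriminant of $q$ is $-\frac{t^2}4\det(-tQ)$, which is nonzero. ∎

## 7. References

[BD] J. Bourgain, C. Demeter, *Decouplings for curves and hypersurfaces with nonzero Gaussian curvature*, J. Anal. Math. **133** (2017), 279–311.

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. **44** (2000), 884–888.

[D] L. van den Dries, *Tame topology and o-minimal structures*, Cambridge University Press, 1998.

[DM] L. van den Dries, C. Miller, *On the real exponential field with restricted analytic functions*, Israel J. Math. **85** (1994), 19–56.

[E] L. Ehrenpreis, *Solution of some problems of division. I*, Amer. J. Math. **76** (1954), 883–903.

[F] C. Fefferman, *A note on spherical summation multipliers*, Israel J. Math. **15** (1973), 44–52.

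[Fr] J. Franke, *On the spaces $F^s_{pq}$ of Triebel–Lizorkin type: pointwise multipliers and spaces on domains*, Math. Nachr. **125** (1986), 29–68.

[HN] P. Hartman, L. Nirenberg, *On spherical image maps whose Jacobians do not change sign*, Amer. J. Math. **81** (1959), 901–920.

[H1] L. Hörmander, *On the theory of general partial differential operators*, Acta Math. **94** (1955), 161–248.

[H2] L. Hörmander, *Local and global properties of fundamental solutions*, Math. Scand. **5** (1957), 27–39.

[H3] L. Hörmander, *The analysis of linear partial differential operators I*, Springer, Berlin, 1983.

[H4] L. Hörmander, *On local integrability of fundamental solutions*, Ark. Mat. **37** (1999), 121–140.

[KeT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. **120** (1998), 955–980.

[KT] C. E. Kenig, P. A. Tomas, *$L^p$ behavior of certain second order partial differential operators*, Trans. Amer. Math. Soc. **262** (1980), 521–531.

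[LY1] J. Li, T. Yang, *Decoupling for smooth surfaces in $\mathbb R^3$*, arXiv:2110.08441.

[LY2] J. Li, T. Yang, *Two principles of decoupling*, arXiv:2407.16108.

[L] W. Littman, *The wave operator and $L_p$ norms*, J. Math. Mech. **12** (1963), 55–68.

[M] B. Malgrange, *Existence et approximation des solutions des équations aux dérivées partielles et des équations de convolution*, Ann. Inst. Fourier **6** (1955–56), 271–355.

[MS] D. Marker, C. Steinhorn, *Definable types in o-minimal theories*, J. Symbolic Logic **59** (1994), 185–198.

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. **129** (2007), 61–103.

[Pu] L. Pukánszky, *Leçons sur les représentations des groupes*, Dunod, Paris, 1967.

[RS] K. M. Rogers, A. Seeger, *Endpoint maximal and smoothing estimates for Schrödinger equations*, J. Reine Angew. Math. **640** (2010), 47–66.

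[V] J.-L. Verdier, *Stratifications de Whitney et théorème de Bertini–Sard*, Invent. Math. **36** (1976), 295–312.
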